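\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Perv}{\operatorname{Perv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tG}{\widetilde\Gamma}
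\newcommand{\tI}{\widetilde I}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Geometric Satake for split symmetric pairs]{Geometric Satake for split symmetric pairs: simply laced groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the monoidal category of spherical perverse sheaves on the real affine Grassmannian of a split group of type $ADE$. Its dual is made of two copies of Lusztig's quantum group at a fourth root of unity, glued along their Frobenius quotients. As an application we describe the abelian category generated by the character sheaves of the symmetric pair $(GL_n,O_n)$.
\end{abstract}
\maketitle

\section{Introduction}

Character sheaves for symmetric pairs of classical type have been classified in a series of papers that includes \cite{CVX,VX} and ends with the spin groups \cite{X1}. The cuspidal ones now have a uniform construction \cite{LTVX}; see also \cite{LVX,X2}. For split pairs the answer involves Hecke algebras with parameter $-1$, as first seen by Grinberg \cite{Gri}, and the category generated by the character sheaves is not semisimple. The classification gives the simple objects of this category, but does not say what the category is.

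For the adjoint action of $GL_n$ the corresponding question, even with modular coefficients, is answered by the geometric Satake equivalence \cite{MV,Mau}. In this paper we prove a Satake equivalence for split symmetric pairs of types $A$, $D$ and $E$. The dual object is a quantum group at $q=\sqrt{-1}$, which fits with the Hecke parameter $q^2=-1$.

The set-up is as follows. Let $G$ be a split connected reductive group over $\bR$. Put $\cO=\bR[[t]]$, $\cK=\bR((t))$ and $\Gr=G(\cK)/G(\cO)$. Let $\cP$ be the category of $G(\cO)$-equivariant perverse sheaves on $\Gr$ with complex coefficients. It is monoidal under convolution. Nadler \cite{N} introduced this category and identified a Tannakian subcategory of it. Chen and Nadler \cite{CN2} showed that $\cP$ is also the category of spherical perverse sheaves on the loop space of the split symmetric variety $G_\bC/K$. The whole Satake category has been determined for some non-split real forms \cite{CMNO,CO}. Split symmetric varieties in general have spherical roots of type $N$, and these are excluded from the conjectures of \cite{BZSV}.

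Suppose that $G$ is simply laced. Take Lusztig's quantum group at $q=\sqrt{-1}$ for two copies of the Dynkin diagram of $G$. Keep the generators $E_i,F_i$ of both copies, but keep only the sum of the two divided powers $E_i^{(2)}$ attached to a simple root of $G$, and likewise for the $F_i^{(2)}$. This defines a monoidal category $\cR$ (see \S\ref{s:R}). One may think of it as the category of representations of the fibre product $\check G_q\times_{\check G}\check G_q$ of two quantum Frobenius maps.

\begin{thm}\label{t:intro}
Suppose that $G$ is simply laced, with connected centre and simply connected derived group. Then $\cP$ and $\cR$ are equivalent as monoidal abelian categories.
\end{thm}

The precise statement is Theorem~\ref{t:main}. It applies directly to $GL_n$ and $E_8$. Any simply connected split group of type $ADE$, for instance $Spin(n,n)$, is the derived group of such a $G$, and its Grassmannian is a component of $\Gr$.

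It follows that the representations of Lusztig's quantum group form a full monoidal subcategory of $\cP$ (Corollary~\ref{c:quantum}). For $(GL_n,O_n)$ it follows that the equivariant perverse sheaves on the nilpotent cone, and hence their Fourier transforms, form an explicit Serre subcategory of $\cR$ (Corollary~\ref{c:nil}). We do not treat groups that are not simply laced, nor the derived Satake category.

Our weight functors and fusion product are those of \cite{MV,N}. In rank one we use the method of \cite{FRT}. The proof of cleanness combines Wakimoto sheaves \cite{AB} with a sheaf version of the embedding of Hecke algebras in \cite{BK}. A different geometric realisation of quantum groups, by twisted Whittaker sheaves, is due to Gaitsgory \cite{Ga}. We recall that a connection between real Satake categories and quantum groups has been raised in lectures of T.-H.~Chen. We know of no precise statement in print, and claim no priority for that idea.

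In Section~\ref{s:prelim} we define the two categories. Section~\ref{s:fusion} constructs the fibre functor and computes the leading term of a commutativity isomorphism, which is the source of all the signs. We state the results in Section~\ref{s:results} and prove them in Section~\ref{s:proof}.

\section{Preliminaries and notations}\label{s:prelim}

Throughout, $G$ is as in Theorem~\ref{t:intro}. Let $B=TN$ be a split Borel subgroup, $\Lambda=X_*(T)$ and $X=X^*(T)$. Let $I$ be the set of simple roots and $w_0$ the longest element of the Weyl group. The hypotheses say that the root and coroot lattices are direct summands of $X$ and $\Lambda$. They pass to standard Levi subgroups, for which we keep all the choices made below.

\subsection{Weights and signs}
Choose $\omega_\alpha\in X$ with $\la\omega_\alpha,\check\beta\ra=\delta_{\alpha\beta}$ for $\alpha,\beta\in I$, and put $|\mu|=\sum_\alpha\la\omega_\alpha,\mu\ra$. The group $M=\pi_0(T(\bR))$ has character group $X/2X$. Let
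\[
\tG=\Lambda\times X,\qquad \Gamma=\Lambda\times X/2X,\qquad
r\big((\mu,\chi),(\mu',\chi')\big)=(-1)^{|\mu||\mu'|+\la\chi',\mu\ra}.
\]
Thus $r$ is a bicharacter of $\Gamma$, and also of $\tG$.

Choose signs $\epsilon_\alpha=\pm1$, $\alpha\in I$, which are opposite on adjacent roots. Let $\tI=I\times\{0,1\}$. We write $i\mid\alpha$ if $i\in\tI$ lies over $\alpha$. Define roots $\gamma_i\in\tG$ and coroots $h_i:\tG\to\mathbb Z$ by
\begin{align*}
\gamma_{\alpha,0}&=(\check\alpha,0),& h_{\alpha,0}(\mu,\chi)&=2\la\omega_\alpha,\mu\ra-\epsilon_\alpha\la\chi,\check\alpha\ra,\\
\gamma_{\alpha,1}&=(\check\alpha,\epsilon_\alpha\alpha),& h_{\alpha,1}(\mu,\chi)&=\la\alpha,\mu\ra-h_{\alpha,0}(\mu,\chi).
\end{align*}
Then $(h_i(\gamma_j))$ is the Cartan matrix of the graph in which $(\alpha,0)$ is joined to $(\beta,1)$ whenever $\alpha$ and $\beta$ are adjacent. This graph is a disjoint union $\tI_+\sqcup\tI_-$ of two copies of the diagram of $G$. The $\gamma_i$ span a direct summand of $\tG$, and the values of the $h_i$ can be prescribed arbitrarily. The characters $k_i=r(\,\cdot\,,\gamma_i)$ and $l_i=r(\gamma_i,\cdot\,)$ satisfy
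\begin{equation}\label{e:kl}
k_il_i=(-1)^{h_i},\qquad k_i(\gamma_i)=-1.
\end{equation}

Let $\Gamma^+$ consist of the $(\lambda,\chi)\in\Gamma$ such that $\lambda$ is dominant and $\la\chi,\check\alpha\ra$ is even for each $\alpha\in I$ with $\la\alpha,\lambda\ra=0$. We say that $\gamma=(\lambda,\chi)\in\Gamma^+$ is of \emph{Steinberg type} if all $h_i(\gamma)$ are odd. This means that $\la\alpha,\lambda\ra$ is even and positive and $\la\chi,\check\alpha\ra$ is odd for all $\alpha\in I$.

\subsection{The category $\cR$}\label{s:R}
Let $\Rep_q$ be the category of finite dimensional $\tG$-graded modules over Lusztig's divided power algebra for this root datum at $q=\sqrt{-1}$ \cite{L}. Its simple objects $L_q(\tilde\gamma)$ are indexed by dominant weights. We use the following property of Steinberg modules (see \cite[Chapter 35]{L} and \cite{AP,A}).
\begin{quote}
(St) If all $h_i(\tilde\gamma)$ are odd and positive, then $L_q(\tilde\gamma)$ is projective and its character is given by Weyl's formula.
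\end{quote}
If $S$ is such a module, then $S\otimes S^*\otimes V$ is projective and maps onto $V$. So every object of $\Rep_q$ is a quotient of a direct sum of tensor products of simple objects.

We rescale the generators so that all formulas descend to $\Gamma$. By \eqref{e:kl}, the rule $(\gamma,\gamma_i)\mapsto k_i(\gamma)q^{-h_i(\gamma)}$ is alternating on the root lattice. It therefore extends to an alternating bicharacter of $\tG$, which we write as $\sigma(\gamma,\gamma')/\sigma(\gamma',\gamma)$ for a bicharacter $\sigma$. Conjugate Lusztig's coproduct by $\sigma$; this does not change the monoidal category. Multiply $E_i^{(m)}$ on the right by $\sigma(\gamma_i,\cdot\,)^{-m}$, and $F_i^{(m)}$ by $\sigma(\,\cdot\,,\gamma_i)^m$. Keeping the names, put
\[
e_\alpha=\sum_{i\mid\alpha}E_i^{(2)},\qquad f_\alpha=\sum_{i\mid\alpha}F_i^{(2)}.
\]
For some constants $\kappa_i,\kappa_i'$ the coproduct is now
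\begin{equation}\label{e:coproduct}
\begin{gathered}
\Delta E_i=E_i\otimes1+k_i\otimes E_i,\qquad \Delta F_i=F_i\otimes l_i+1\otimes F_i,\\
\Delta e_\alpha=e_\alpha\otimes1+1\otimes e_\alpha+\textstyle\sum_{i\mid\alpha}\kappa_iE_ik_i\otimes E_i,\\
\Delta f_\alpha=f_\alpha\otimes1+1\otimes f_\alpha+\textstyle\sum_{i\mid\alpha}\kappa'_iF_i\otimes F_il_i.
\end{gathered}
\end{equation}

Consider Lusztig's formula
\[
E_i^{(m)}F_i^{(n)}=\sum_jF_i^{(n-j)}E_i^{(m-j)}\begin{bmatrix}h_i+m-n\\ j\end{bmatrix}.
\]
After rescaling, the $j$-th coefficient becomes a nonzero constant (equal to $1$ for $j=0$) times $k_i^j$ times a Gaussian binomial coefficient at $-1$. For $j=1$ that binomial depends only on the parity of $h_i$. For $j=m=n=2$ it is $\lfloor h_i/2\rfloor$, and we scale $F_i^{(2)}$ so that the constant is then $1$. For $i,j\mid\alpha$ we get
\begin{equation}\label{e:rankone}
\begin{gathered}{}
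[E_i,F_j]=\delta_{ij}\phi_i,\qquad [e_\alpha,F_i]=\phi_i'E_i,\qquad [E_i,f_\alpha]=F_i\phi_i'',\\
[e_\alpha,f_\alpha]=\textstyle\sum_{i\mid\alpha}\lfloor h_i/2\rfloor+\sum_{i\mid\alpha}F_i\phi_i'''E_i,
\end{gathered}
\end{equation}
where the $\phi$'s are functions on $\Gamma$. The sum $\sum_{i\mid\alpha}\lfloor h_i/2\rfloor$ is a function on $\Gamma$ too, since $h_{\alpha,0}+h_{\alpha,1}$ and the parities of the $h_i$ are. Moreover,
\begin{equation}\label{e:cross}
E_i,\ e_\alpha\text{ commute with }F_j,\ f_\beta\qquad(i\mid\alpha,\ j\mid\beta,\ \alpha\ne\beta).
\end{equation}

By a \emph{module} we mean a finite dimensional $\Gamma$-graded vector space with raising operators $E_i,e_\alpha$ of degrees $\gamma_i,2\gamma_{\alpha,0}$ and lowering operators $F_i,f_\alpha$ of the opposite degrees. No relations are imposed. Modules form a monoidal abelian category by \eqref{e:coproduct}, and each object of $\Rep_q$ restricts to a module. We define $\cR$ to be the full subcategory of subquotients of such restrictions.

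Each $\gamma\in\Gamma^+$ has a dominant lift $\tilde\gamma\in\tG$ with $h_i(\tilde\gamma)\le1$ for all $i\in\tI_+$. Let $L(\gamma)\in\cR$ be the restriction of $L_q(\tilde\gamma)$.

\begin{lemma}\label{l:alg}
{\rm (i)} The module $L(\gamma)$ is simple.

{\rm (ii)} Suppose that a module satisfies \eqref{e:rankone} and \eqref{e:cross}, and has a nonzero vector of weight $\gamma\in\Gamma^+$ killed by the raising operators. Then $L(\gamma)$ is a subquotient of it.

{\rm (iii)} The category $\cR$ consists of the subquotients of direct sums of tensor products of the $L(\gamma)$.
\end{lemma}

\begin{proof}
(i) Write $L_q(\tilde\gamma)=L_+\boxtimes L_-$, with highest weight vector $v_+\otimes v_-$. For $i\in\tI_+$ we have $F_i^{(2)}v_+=0$. By the Serre relations, $L_+$ is spanned by monomials in the $F_i$, $i\in\tI_+$, applied to $v_+$. So the quotient of $L(\gamma)$ by the images of these $F_i$ is $v_+\otimes L_-$. On this quotient $f_\alpha$ acts as the divided power of the second copy. Hence the lowering operators generate $L(\gamma)$ from $v_+\otimes v_-$. The same argument for the contragredient module shows that no other line is killed by all raising operators.

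(ii) The relations move raising operators to the right of lowering operators. Thus there is a universal highest weight module of weight $\gamma$, and it has a unique simple quotient.

(iii) The proof of (i) also works with $\tI_+$ and $\tI_-$ interchanged. Every simple object of $\Rep_q$ is the tensor product of two simple objects, on each of which one copy acts trivially. By (i) and (ii) both restrict to modules $L(\gamma)$. Now use the remark following (St).
\end{proof}

\subsection{The real affine Grassmannian}
The $G(\cO)$-orbits on $\Gr$ are the $\Gr^\lambda=G(\cO)t^\lambda$ with $\lambda$ dominant. They have dimension $|\lambda|-|w_0\lambda|$. Let $S_\mu=N(\cK)t^\mu$, and let $S_\mu^-$ be the corresponding orbit of the opposite group. The estimate of \cite[Theorem 3.2]{MV} for the complex points gives
\begin{equation}\label{e:dim}
\dim S_\mu\cap\Gr^\lambda\le|\mu|-|w_0\lambda|,\qquad \dim S^-_\mu\cap\Gr^\lambda\le|\lambda|-|\mu|.
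\end{equation}
All complexes are equivariant, constructible and supported on finitely many orbits. We normalise $\cP$ by placing local systems on $\Gr^\lambda$ in degree $|w_0\lambda|$. On each component of $\Gr$ this is a shift of the middle perversity.

The stabiliser of $t^\lambda$ has component group $M/\la\check\alpha(-1):\la\alpha,\lambda\ra=0\ra$. To $\gamma=(\lambda,\chi)\in\Gamma^+$ we attach the local system on $\Gr^\lambda$ with character
\begin{equation}\label{e:label}
\chi+\textstyle\sum_{\beta>0}\la\beta,\lambda\ra\beta.
\end{equation}
The second term is the orientation character of the open cell $S_\lambda\cap\Gr^\lambda$. We denote the three extensions of this shifted local system by $j_!(\gamma)$, $j_*(\gamma)$ and $\IC(\gamma)$; the first two are derived. The $\IC(\gamma)$, $\gamma\in\Gamma^+$, are the simple objects of $\cP$.

\section{Weight functors and fusion}\label{s:fusion}

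\subsection{Weight functors}
Put $\Omega(A)=\bigoplus_\mu H_c^*(S_\mu,A)$. The group $M$ acts on each summand, so $\Omega(A)=\bigoplus_{\gamma\in\Gamma}\Omega_\gamma(A)$ is $\Gamma$-graded. By \eqref{e:label}, the highest weight of $\Omega(\IC(\gamma))$ is $\gamma$, and it has multiplicity one.

\begin{lemma}\label{l:weight}
A complex $A$ lies in $\cP$ if and only if each $H_c^*(S_\mu,A)$ is concentrated in degree $|\mu|$. The functor $\Omega$ is exact and faithful on $\cP$. Verdier duality does not change $\dim\Omega(A)$.
\end{lemma}

\begin{proof}
Hyperbolic localisation \cite{Br}, in the topological form of \cite{GM} (see also \cite{N}), identifies $H_c^*(S_\mu,A)$ with the cohomology of $A$ with supports in $S_\mu^-$. For perverse $A$ the two estimates \eqref{e:dim} bound its degree from above and below by $|\mu|$. If $\Gr^\lambda$ is open in the support of $A$, then $H_c^*(S_{w_0\lambda},A)$ is the stalk at $t^{w_0\lambda}$. So $\Omega$ is conservative, and the first two claims follow. The last holds because $w_0$ exchanges the two families of orbits.
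\end{proof}

\subsection{Fusion}
Let $Q=LU$ be a standard parabolic subgroup. Let $\CT_L$ be pull-back to $\Gr_Q$ followed by direct image with compact supports to $\Gr_L$. Then $\Omega=\Omega_L\circ\CT_L$, so $\CT_L$ is t-exact by Lemma~\ref{l:weight}.

\begin{prop}\label{p:fusion}
{\rm (i)} The functors $\CT_L$ and $\Omega$ are monoidal, compatibly with the equality $\Omega=\Omega_L\circ\CT_L$.

{\rm (ii)} There are natural isomorphisms $c:A*A'\to A'*A$ such that, for $v\in\Omega_\gamma(A)$ and $v'\in\Omega_{\gamma'}(A')$,
\[
c(v\otimes v')=r(\gamma,\gamma')\,v'\otimes v+\textstyle\sum u'\otimes u,
\]
where the $\Lambda$-weight of each $u$ is strictly higher than that of $v$.
\end{prop}

\begin{proof}
Consider the real Beilinson--Drinfeld Grassmannian over $\bR^n$. Let $A_1\circledast\dots\circledast A_n$ be the direct image of the twisted product of the $A_j$ from the space of chains of modifications at $x_1,\dots,x_n$. It restricts to the convolution over $0$, and to the exterior product where the $x_j$ are distinct. Everything is equivariant for the constant group $G(\bR)$. This suffices, since the kernel of $G(\cO)\to G(\bR)$ is contractible.

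Fix a chamber of $\bR^n$, that is, an ordering of the $x_j$. Call a complex over the closed chamber \emph{good} if it is the $*$-extension of its restriction to the open chamber. An isomorphism of good complexes over the open chamber extends uniquely. Fusion products are good: the twisted product is locally constant along $\bR^n$, and the direct image is proper.

(i) Stratify the chains whose last term has a $Q$-structure by the components of $\Gr_Q$ containing the successive modifications. This exhibits the constant term of $A_1\circledast\dots\circledast A_n$, taken in the family, as an iterated extension of fusion products of summands of the $\CT_LA_j$. So it is good. Over $x_1<\dots<x_n$ it is identified with $\CT_LA_1\circledast\dots\circledast\CT_LA_n$ by the K\"unneth formula. Extend this identification and restrict to $0$. The case $n=2$ gives the monoidal structure. Uniqueness of the extension gives associativity, using the two faces of the chamber for $n=3$, and also the compatibility.

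(ii) Over $x_1>x_2$ we identify $A\circledast A'$ with the pull-back of $A'\circledast A$ under the exchange of $x_1$ and $x_2$. Extension to $0$ defines $c$. By the stratification in (i), for $Q=B$, the weight spaces of $A\circledast A'$ form a local system on $\bR^2$. The map $\Omega(c)$ is parallel transport from $x_1<x_2$ to $x_1>x_2$, followed by the flip with its Koszul sign.

Write $\gamma=(\mu,\chi)$ and $\gamma'=(\mu',\chi')$. The Koszul sign is $(-1)^{|\mu||\mu'|}$. The closure of $S_\mu$ lies in $\bigcup_{\nu\le\mu}S_\nu$, so transport preserves the filtration by lower bounds on $\mu$. On the graded piece $(\mu,\mu')$, the second factor is twisted by the fibre at $x_2$ of the $T$-bundle obtained by modification at $x_1$. The global trivialisation of this fibre differs by $(x_2-x_1)^{\mu}$ from the one used off the diagonal. So crossing the diagonal acts on the second factor by $\mu(-1)\in M$, that is, by $(-1)^{\la\chi',\mu\ra}$.
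\end{proof}

By (i) and Lemma~\ref{l:weight}, convolution is exact on $\cP$. Since supports are compact, the usual adjunctions show that every complex has left and right duals. Up to orientation twists, these are the Verdier dual of its pull-back under inversion. Monoidal functors preserve duals, so Lemma~\ref{l:weight} shows that $\cP$ is rigid. We write $A^\vee$ for the dual with $\Hom(A_1*A^\vee,A_2)=\Hom(A_1,A_2*A)$.

\subsection{Stalks of convolutions}

\begin{lemma}\label{l:stalk}
Let $A\in\cP$ have support $Y$. Let $\gamma=(\lambda,\chi)\in\Gamma^+$ with $\lambda$ regular, and let $\nu=w_0\lambda+\mu$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\mu=0$, and $\lambda$ is far from the walls, depending on $Y$;
\item[(b)] $I=\{\alpha\}$, $\dim Y\le2$ and $\la\alpha,\nu\ra\le-2$.
\end{enumerate}
Then the stalk of $A*j_!(\gamma)$ at $t^\nu$ is the tensor product of the $M$-modules $H_c^*(S_\mu,A)$ and $j_!(\gamma)_{t^{w_0\lambda}}$. In particular it lies in degree $|\nu|$.
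\end{lemma}

\begin{proof}
Put $\lambda^*=-w_0\lambda$. The stalk is the compactly supported cohomology of $A$ on $Y\cap t^\nu\Gr^{\lambda^*}$, twisted by a local system. This local system is constant on the cell $t^\nu N(\cO)t^{\lambda^*}\subset S_\mu$. So it suffices to show that both $Y\cap t^\nu\Gr^{\lambda^*}$ and $Y\cap S_\mu$ lie in this cell.

In case (a), the groups $t^\nu N(\cO)t^{-\nu}$ exhaust $N(\cK)$, which deals with the second set. Take a point of $\Gr^{\lambda^*}$ outside the open Iwahori orbit $N(\cO)t^{\lambda^*}$. The closure of its orbit under $T(\bC)$ and loop rotation contains some $t^{w\lambda^*}$ with $w\ne1$. If the point lay in $t^{-\nu}Y$, then $t^{w\lambda^*-\lambda^*}$ would lie in $Y$. This is impossible for $\lambda$ far from the walls.

In case (b), work in the Bruhat--Tits tree. The geodesic from a point of $Y$ to the end fixed by $N(\cK)$ passes through $t^\nu$. So the horosphere containing the point is determined by its distance to $t^\nu$, which gives both inclusions.
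\end{proof}

\section{The Satake category}\label{s:results}

\begin{thm}\label{t:main}
The functor $\Omega$ lifts to an equivalence of monoidal categories $\Phi:\cP\to\cR$. It takes $\IC(\gamma)$ to $L(\gamma)$ for every $\gamma\in\Gamma^+$.
\end{thm}

Let $\Rep_q(\check G)$ be the category of finite dimensional modules over Lusztig's quantum group for the dual group $\check G$ at $q=\sqrt{-1}$.

\begin{corollary}\label{c:quantum}
{\rm (i)} The category $\Rep_q(\check G)$ is equivalent to a full monoidal subcategory of $\cP$ which is closed under subquotients.

{\rm (ii)} Let $\gamma=(\lambda,\chi)\in\Gamma^+$. Choose $\lambda_+\in\Lambda$ such that $\la\alpha,\lambda_+\ra\in\{0,1\}$ has the parity of $h_i(\gamma)$ whenever $i\in\tI_+$ and $i\mid\alpha$. Then $\dim H_c^*(S_\mu,\IC(\gamma))$ is the multiplicity of $\mu$ in the tensor product of the simple objects of $\Rep_q(\check G)$ with highest weights $\lambda_+$ and $\lambda-\lambda_+$.
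\end{corollary}

Now let $G=GL_n$. Let $\cN_1$ be the cone of nilpotent symmetric complex $n\times n$ matrices. Fourier transform identifies $\Perv_{O_n}(\cN_1)$ with the Serre category generated by the character sheaves of $(GL_n,O_n)$.

\begin{corollary}\label{c:nil}
The category $\Perv_{O_n}(\cN_1)$ is equivalent to the Serre subcategory of $\cR$ generated by the $L(\lambda,\chi)$ such that $\lambda$ is a partition of $n$ and $\chi_j=0$ whenever $\lambda_j=0$. The sheaf corresponding to $L(\lambda,\chi)$ is an IC sheaf of the orbit with Jordan type $\lambda$.
\end{corollary}

\section{Proof of the main theorem~\ref{t:main} and corollaries}\label{s:proof}

We first construct $\Phi$ in semisimple rank one, which supplies the operators for all $G$. We then show that the sheaves of Steinberg type are clean. This gives their dimensions, and a count of homomorphisms finishes the proof.

\subsection{Semisimple rank one}
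In this subsection $I=\{\alpha\}$, and we identify $\tI$ with $\{0,1\}$. Let $s$ be the simple reflection.

\begin{prop}\label{p:rankone}
{\rm (i)} The functor $\Omega$ lifts to a monoidal functor $\cP\to\cR$.

{\rm (ii)} If $\gamma$ is of Steinberg type, then $j_!(\gamma)=j_*(\gamma)$.
\end{prop}

\begin{proof}
The central element $\check\alpha(-1)$ acts on weight spaces by $(-1)^{h_0}$. The parity of $h_0+h_1$ is constant on each component of $\Gr$. So $\cP$ is the direct sum of four subcategories, according to the parities of $h_0$ and $h_1$. Let $\cP^{\St}$ be the one where both are odd. By Tannakian reconstruction, $\cP$ is the category of finite dimensional comodules over the Hopf algebra $H$ of matrix coefficients of $\Omega$.

\smallskip
\emph{Step 1: generators.}
Let $\Gamma_0$ be the group of $\gamma=(\mu,\chi)\in\Gamma^+$ with $\la\alpha,\mu\ra=0$. These index the one dimensional objects $\delta_\gamma$ of $\cP$. Choose $\varpi\in\Lambda$ with $\la\alpha,\varpi\ra=1$, and choose $\eta_i\in\Gamma^+$ over $\varpi$ with $h_i(\eta_i)$ odd. Let $V_i=\IC(\eta_i)$, a shifted local system on $\Gr^\varpi=\bR\mathbb P^1$. If its character at $t^\varpi$ is $\chi$, then its weights are $(\varpi,\chi+\alpha)$ and $(s\varpi,s\chi)$. Thus $\Omega(V_i)$ has a basis $v_1,v_2$ of weights $\eta_i$ and $\eta_i-\gamma_i$.

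The weights of $V_0*V_1$ and of $V_i*\delta_\gamma$ are distinct. So on these objects $c$ is the flip multiplied by $r$. On $V_i*V_i$ put $c'=r(\eta_i,\eta_i)c$ and $k=k_i(\eta_i)$. By Proposition~\ref{p:fusion} and \eqref{e:kl}, $c'$ fixes $v_1\otimes v_1$ and $v_2\otimes v_2$, and
\[
c'(v_1\otimes v_2)=k\,v_2\otimes v_1,\qquad c'(v_2\otimes v_1)=-k\,v_1\otimes v_2+z\,v_2\otimes v_1
\]
for some $z\in\bC$.

We claim that $z=2$. Let $Z=\IC(2\eta_0)=\IC(2\eta_1)$. It is the IC sheaf of the constant local system on a surface whose singular point is the vertex of a double cone. So its stalk there has dimension two in the lowest degree. The stalk of $V_i*V_i$ at this point is the cohomology of a rank one local system on a circle. Hence $Z$ is not a direct summand of $V_i*V_i$. If $z\ne2$, then $1$ is not an eigenvalue of $c'$ on the middle weight space. The $1$-eigenspace of $c'$ would then be a direct summand isomorphic to $Z$. This proves the claim.

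It follows that $(c'-1)^2=0$. The image of $c'-1$ is spanned by $v_1\otimes v_2-k\,v_2\otimes v_1$, and is isomorphic to $\delta_{2\eta_i-\gamma_i}$. The kernel modulo the image is $Z$, with basis $v_1\otimes v_1$, $v_2\otimes v_2$. We rescale the basis of $\Omega(V_1)$ so that the two bases of $\Omega(Z)$ agree.

\smallskip
\emph{Step 2: relations.}
Let $y^{(i)}_{ab}$ be the matrix coefficients of $V_i$, and $g_\gamma$ that of $\delta_\gamma$. For fixed $i$, with $g=g_{2\eta_i-\gamma_i}$, Step 1 gives
\begin{equation}\label{e:frt}
\begin{gathered}
y_{a1}y_{a2}=ky_{a2}y_{a1},\qquad y_{2a}y_{1a}=-ky_{1a}y_{2a},\qquad y_{21}y_{12}=-y_{12}y_{21},\\
y_{11}y_{22}-ky_{12}y_{21}=y_{22}y_{11}+ky_{12}y_{21}=g.
\end{gathered}
\end{equation}
It also gives $g_\gamma g_{\gamma'}=g_{\gamma+\gamma'}$ and
\begin{equation}\label{e:squares}
(y^{(0)}_{ab})^2=(y^{(1)}_{ab})^2.
\end{equation}
Finally, coefficients of different generators commute up to the signs prescribed by $r$.

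Let $\widehat H$ be the algebra with these generators and relations. The relations express that certain linear maps are maps of comodules. So $\widehat H$ is a bialgebra, with a bialgebra map to $H$. By \eqref{e:frt} the squares $y_{ab}^2$ are central, and form a multiplicative matrix with determinant $g^2$. Hence $\widehat H$ has comodules $Z_m=\operatorname{Sym}^mZ$, which are direct summands of $Z^{\otimes m}$. We use the same names for their images in $\cP$.

The same relations hold in $\cR$ for the modules $L(\eta_i)$ and $L(\gamma)$, $\gamma\in\Gamma_0$. Indeed, \eqref{e:kl} and \eqref{e:coproduct} show that the formulas for $c$ in Step 1, with $z=2$, define maps of modules. On the two subquotients $\ker(c'-1)/\operatorname{im}(c'-1)$ the $E_j$ and $F_j$ vanish, and $e_\alpha f_\alpha$ is $1$ on the highest weight by \eqref{e:rankone}. So these subquotients are isomorphic. We obtain a monoidal functor from $\widehat H$-comodules to $\cR$ which preserves the $\Gamma$-grading. To prove (i) it remains to show that $\widehat H=H$.

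\smallskip
\emph{Step 3: proof of} (ii).
The object $\St=V_0*V_1$ lies in $\cP^{\St}$. Complexes on which $\check\alpha(-1)$ acts by $-1$ have no stalks or costalks on zero dimensional orbits. So $\St=j_!(\eta_0+\eta_1)=j_*(\eta_0+\eta_1)$.

Let $\la\alpha,\lambda\ra>0$. The nonempty sets $S_\mu\cap\Gr^\lambda$ are affine spaces for the two extreme $\mu$, and products of $\bR^\times$ with an affine space otherwise. They attain the bound \eqref{e:dim}. So $j_!(\lambda,\chi)$ is perverse and $\dim\Omega(j_!(\lambda,\chi))=2\la\alpha,\lambda\ra$.

By Lemma~\ref{l:stalk}(b) and induction, the stalks of $Z^{*m}*\St*\delta_\gamma$ on each $\Gr^\lambda$ lie in degree $|w_0\lambda|$. Equivalently, this object is an iterated extension of objects $j_!(\gamma')$. The same then holds for its summand $Z_m*\St*\delta_\gamma$. The open orbit in the support of this summand has $\la\alpha,\lambda\ra=2m+2$, and its weight spaces have total dimension $4(m+1)$. Hence
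\begin{equation}\label{e:stein}
Z_m*\St*\delta_\gamma=j_!(2m\eta_0+\eta_0+\eta_1+\gamma).
\end{equation}
Verdier duality commutes with convolution, and preserves $Z$ and $\St$ up to shifts and factors $\delta_{\gamma'}$. By Lemma~\ref{l:weight}, the same argument shows that the Verdier dual of \eqref{e:stein} is a $!$-extension. Each weight of Steinberg type occurs in \eqref{e:stein} for exactly one pair $(m,\gamma)$. This proves (ii).

\smallskip
\emph{Step 4: $\widehat H=H$.}
By (ii), $\cP^{\St}$ is semisimple, so $\St$ is projective in $\cP$. By rigidity, every object is a quotient of a direct sum of products of simple objects. Every simple object is a subquotient of a product of the $V_i$ and $\delta_\gamma$, because $\eta_0$, $\eta_1$ and $\Gamma_0$ generate $\Gamma^+$. So $\widehat H\to H$ is onto.

Grade $\widehat H$ by the parities of the degrees in $y^{(0)}$ and $y^{(1)}$. This matches the four summands of $\cP$. By \eqref{e:frt}, a cubic monomial in the $y^{(i)}_{ab}$ is a combination of generators multiplied by squares or by $g$. So the part of $\widehat H$ that is odd in both variables is spanned by the matrix coefficients of the comodules $Z_m\otimes V_0\otimes V_1\otimes\delta_\gamma$. Their images \eqref{e:stein} are simple and pairwise non-isomorphic. Hence these coefficients are linearly independent in $H$, and this part of $\widehat H$ injects.

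Let $x$ be any homogeneous element of the kernel. Multiplication by coefficients of $V_0$, of $V_1$, or of $V_0\otimes V_1$ moves it into that part. So $x$ is killed by all coefficients of one of these comodules. Then it is killed by a unit $g_\gamma$, and $x=0$.
\end{proof}

\subsection{Clean sheaves}
We return to general $G$.

\begin{prop}\label{p:clean}
Let $\gamma=(\lambda,\chi)$ be of Steinberg type. Then $j_!(\gamma)=j_*(\gamma)=\IC(\gamma)$, and $\dim\Omega(\IC(\gamma))=\dim L(\gamma)$.
\end{prop}

\begin{proof}
We ignore shifts in proving the first claim. Let $\cI\subset G(\cO)$ be the Iwahori subgroup attached to $B$. For a parahoric subgroup $\cI\subset\cQ\subset G(\cO)$, let $D(\cQ)$ be the convolution category of $\cQ$-equivariant complexes on $G(\cK)/\cQ$. Let $\av_\cQ:D(\cI)\to D(\cQ)$ be the proper direct image along the map of double quotients.

Let $\nabla_\mu$ and $\Delta_\mu$ be the $*$- and $!$-extensions of the constant sheaf on $\cI t^\mu\cI/\cI$. Let $\delta_\chi$ be the skyscraper at the base point with character $\chi$. As over $\bC$, the $*$-extensions from cells multiply when lengths add, and they are invertible. The latter reduces to a simple reflection. There it holds because two points cut $\bR\mathbb P^1$ into two intervals, and an interval has no cohomology with a $!$-condition at one end and a $*$-condition at the other.

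For dominant $\mu$, the product $\nabla_\mu*\Delta_{-\mu}$ is the skyscraper with character $\sum_{\beta>0}\la\beta,\mu\ra\beta$. This character is trivial on the lattice $\Lambda_{\rm ev}$ of coweights on which all roots are even. So there are Wakimoto objects $J_\mu$, $\mu\in\Lambda_{\rm ev}$, with $J_\mu*J_{\mu'}\cong J_{\mu+\mu'}$. They equal $\nabla_\mu$ for dominant $\mu$ and $\Delta_\mu$ for antidominant $\mu$.

For $\mu$ regular and dominant or antidominant, the quotient of the stabilisers of $t^\mu$ in $G(\cO)$ and in $\cI$ is the affine space $N^-(\bR)$. In the dominant case, $\av_{G(\cO)}(\delta_\chi*J_\mu)$ is therefore the $*$-extension of the local system with character $\chi$ at $t^\mu$. In the antidominant case it is the $!$-extension of the one with character $\chi+\sum_{\beta>0}\beta$ at $t^\mu$.

Let $\alpha\in I$, with reflection $s$ and minimal parahoric subgroup $\cQ$. We claim that
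\begin{equation}\label{e:functional}
\av_\cQ(\delta_\chi*J_\mu)\cong\av_\cQ(\delta_\chi*J_{s\mu})\qquad(\mu\in\Lambda_{\rm ev},\ \la\alpha,\mu\ra>0).
\end{equation}
Applied along a reduced expression of $w_0$, starting from $\lambda$, this shows that $j_*(\gamma)$ is a $!$-extension. We prove \eqref{e:functional} in three steps.

First let $I=\{\alpha\}$. Since $\la\chi,\check\alpha\ra$ is odd we have $\chi+\alpha=s\chi$. So the two local systems agree, and \eqref{e:functional} is Proposition~\ref{p:rankone}(ii).

Next let $G$ be arbitrary and $\mu$ dominant. Let $LU$ be the standard parabolic subgroup attached to $\alpha$. Let $L^+$ be the monoid of $g\in L(\cK)$ such that
\[
gU(\cO)g^{-1}\subset U(\cO),\qquad g^{-1}U^-(t\cO)g\subset U^-(t\cO).
\]
It is a closed union of $L(\cO)$-double cosets, and it contains $t^\mu$ and $t^{s\mu}$. Let $\cQ'$ be $\cI$ or $\cQ$, and put $\cQ'_L=\cQ'\cap L(\cK)$. By the Iwahori factorisation, $G^+=\cQ'L^+\cQ'$ equals $U(\cO)L^+U^-(t\cO)$. The projection $G^+/\cQ'\to L^+/\cQ'_L$ is a fibre bundle with fibres $U(\cO)/gU(\cO)g^{-1}$.

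Let $\iota$ be pull-back along this projection, followed by $*$-direct image to $G(\cK)/\cQ'$. The map $(u_1,u_2)\mapsto u_1g_1u_2g_1^{-1}$ identifies the twisted product of the fibres over $g_1$ and $g_2$ with the fibre over $g_1g_2$. So $\iota$ commutes with convolution, by base change. For the same reason it commutes with $\av_\cQ$. It takes $\nabla^L_\nu$ to $\nabla_\nu$ for dominant $\nu$. Now $\mu+s\mu$ is dominant, so $\iota(J^L_{s\mu})*\nabla_\mu\cong\nabla_{\mu+s\mu}$. Hence $\iota(J_{s\mu}^L)\cong J_{s\mu}$, and \eqref{e:functional} for $L$ implies \eqref{e:functional} for $G$.

Finally, for general $\mu$, choose a dominant $\nu\in\Lambda_{\rm ev}$ with $\la\alpha,\nu\ra=0$ and $\mu+\nu$ dominant. The map $\cI t^{-\nu}\cI/\cI\to\cQ t^{-\nu}\cQ/\cQ$ is a bijection. So $\av_\cQ(A*\Delta_{-\nu})$ is the convolution of $\av_\cQ(A)$ with the $!$-extension of the constant sheaf on the latter orbit. Thus \eqref{e:functional} for $\mu$ follows from \eqref{e:functional} for $\mu+\nu$. This proves the first claim.

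The dimension of $H_c^*(S_\mu,j_!(\gamma))$ is now $(-1)^{|\mu|-|w_0\lambda|}$ times the compactly supported Euler characteristic of $S_\mu\cap\Gr^\lambda$. Over every field $F$ this intersection is a disjoint union of pieces $F^a\times(F^\times)^b$, indexed independently of $F$ \cite{PRS}. So the Euler characteristic is the value at $u=-1$ of its number of points over a field with $u$ elements. Macdonald's formula \cite{Mac} gives
\[
\sum_\mu\dim H_c^*(S_\mu,j_!(\gamma))\,e^\mu
=\sum_{w}w\Big(e^\lambda\prod_{\beta>0}\frac{1-u^{-1}e^{-\check\beta}}{1-e^{-\check\beta}}\Big)\Big|_{u=-1}.
\]
This is the product of the Weyl characters with highest weights $\check\rho$ and $\lambda-\check\rho$. By (St) it is the $\Lambda$-graded character of $L(\gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Apply Proposition~\ref{p:rankone} to $\CT_LA$ for each standard Levi subgroup $L$ of semisimple rank one. This makes $\Omega(A)$ into a module $\Phi(A)$ satisfying \eqref{e:rankone}. The functor $\Phi$ is exact and faithful, and it is monoidal by Proposition~\ref{p:fusion}.

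If two modules satisfy \eqref{e:cross}, then so does their tensor product. Indeed, the terms of \eqref{e:coproduct} have the forms $x'\,r(\,\cdot\,,\deg x'')\otimes x''$ and $y'\otimes y''\,r(\deg y',\cdot\,)$. Multiplying two such terms in either order produces the same sign $r(\deg y',\deg x'')$.

Assume for the moment that
\begin{equation}\label{e:assume}
\Phi(\IC(\gamma))\text{ satisfies \eqref{e:cross} for all }\gamma\in\Gamma^+.
\end{equation}
Let $S=\IC(\gamma)$ be of Steinberg type. By Lemma~\ref{l:alg}(ii) and Proposition~\ref{p:clean}, we have $\Phi(S)\cong L(\gamma)$. The object $S^\vee$ is simple, and its highest weight is minus the lowest weight of $L(\gamma)$. So it is also of Steinberg type, and $\Phi(S^\vee)$ is simple.

Let $v$ be a highest weight vector of $\Phi(S)$ and $v'$ a lowest weight vector of $\Phi(S^\vee)$. The raising operators generate $v\otimes\Phi(S^\vee)$ from $v\otimes v'$. The lowering operators then generate all of $\Phi(S*S^\vee)$. So evaluation at $v\otimes v'$ gives injections
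\begin{equation}\label{e:inject}
\Hom(S*S^\vee,A)\hookrightarrow\Hom(\Phi(S*S^\vee),\Phi(A))\hookrightarrow\Omega_0(A)
\end{equation}
for every $A\in\cP$.

Fix $A$, and take $\gamma=(\lambda,\chi)$ with $\lambda$ far from the walls. By rigidity the first space in \eqref{e:inject} is $\Hom(A'*S,S)$ for a dual $A'$ of $A$. As $S=j_*(\gamma)$, this is the space of $M$-maps between the stalks at $t^{w_0\lambda}$. As $S=j_!(\gamma)$, Lemma~\ref{l:stalk}(a) shows that its dimension is $\dim\Omega_0(A')=\dim\Omega_0(A)$. Hence the maps \eqref{e:inject} are bijective. In particular, the submodule generated by a vector of weight zero in $\Phi(A)$ is the image of a morphism $S*S^\vee\to A$ in $\cP$.

Now let $V\subset\Phi(A)$ be any submodule, and let $w\in V$ have weight $\eta$. Since $\Gamma^+$ generates $\Gamma$, there is a product $C$ of simple objects with a nonzero vector $w'\in\Omega_{-\eta}(C)$. Apply the preceding paragraph to $w\otimes w'\in\Omega_0(A*C)$. We get a morphism $S*S^\vee\to A*C$ whose image contains $w\otimes w'$ and lies in $V\otimes\Phi(C)$. The image of the adjoint morphism
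\[
S*S^\vee*C^\vee\longrightarrow A
\]
contains $w$ and lies in $V$. So $V$ comes from a subobject of $A$.

Applied to graphs of module maps, this shows that $\Phi$ is full. It also shows that $\Phi(\IC(\gamma))$ is simple for every $\gamma\in\Gamma^+$, hence isomorphic to $L(\gamma)$. Taking $V=\Phi(A)$, we see that every object of $\cP$ is a quotient of a direct sum of products of simple objects. By Lemma~\ref{l:alg}(iii), the essential image of $\Phi$ is $\cR$. Thus \eqref{e:assume} implies the theorem.

It remains to prove \eqref{e:assume}. There is nothing to prove if $|I|\le1$. Let $I=\{\alpha,\beta\}$. The monoid $\Gamma^+$ is generated by the $(\varpi,\chi)\in\Gamma^+$ with $\la\alpha+\beta,\varpi\ra\le1$. The $\Lambda$-weights of $\IC(\varpi,\chi)$ form the Weyl group orbit of $\varpi$. No two of them differ by $m\check\alpha-n\check\beta$ with $m,n\in\{1,2\}$. So \eqref{e:cross} holds on these objects. Every simple object is a subquotient of a product of them, so \eqref{e:assume} holds.

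The theorem is therefore true in semisimple rank two, and there \eqref{e:cross} holds on all objects. For general $G$, apply this to $\CT_L\IC(\gamma)$ for each standard Levi subgroup $L$ of semisimple rank two. \qed

\subsection{Proofs of Corollary~\ref{c:quantum} and Corollary~\ref{c:nil}}

\begin{proof}[Proof of Corollary~\ref{c:quantum}]
The common kernel of the $h_i$, $i\in\tI_+$, maps onto $\Lambda$, and it contains the roots $\gamma_j$, $j\in\tI_-$. The coroot lattice is a direct summand of $\Lambda$, so there is a section taking the simple coroots to these $\gamma_j$. The objects of $\Rep_q$ with weights in the image of this section form the category $\Rep_q(\check G)$. On them $e_\alpha$ and $f_\alpha$ act as the divided powers, and the $\Gamma$-grading determines the $\Lambda$-grading. This proves (i). Part (ii) follows from the definition of $L(\gamma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nil}]
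Let $\cN_\bR$ be the cone of real nilpotent matrices. By \cite{CN1} there is an $O_n(\bR)$-equivariant homeomorphism $\cN_1\cong\cN_\bR$ which matches $O_n(\bC)$-orbits and $GL_n(\bR)$-orbits of the same Jordan type. Both groups retract onto $O_n(\bR)$. So $\Perv_{O_n}(\cN_1)\cong\Perv_{GL_n(\bR)}(\cN_\bR)$.

Let $Y\subset\Gr$ be the space of lattices of colength $n$ in $\cO^n$. The action of $t$ on the quotient by a lattice defines a submersion $p:Y\to\cN_\bR/GL_n(\bR)$. The shifted pull-back $p^*$ is exact and takes simple objects to simple objects. The local systems which arise are those whose character is trivial on the coordinates with $\lambda_j=0$. By \eqref{e:label}, they give the $\IC(\lambda,\chi)$ with $\chi_j\equiv n \pmod 2$ whenever $\lambda_j=0$. Let $\cP_n$ be the Serre subcategory generated by these.

The map $x\mapsto(t-x)\cO^n$ embeds $\cN_\bR$ as an open subset of $Y$ which meets every orbit. Restriction to it is an exact functor $\cP_n\to\Perv_{GL_n(\bR)}(\cN_\bR)$. It is bijective on simple objects and has the right inverse $p^*$. To prove that it is an equivalence, it suffices, by induction on length, to show that it is injective on $\Ext^1(A,A')$ for simple $A,A'$.

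If $A$ and $A'$ have the same support, this group vanishes. Otherwise, by Verdier duality, we may assume that the support of $A$ does not contain that of $A'$. Let $j$ be the inclusion of the open orbit in the support of $A$. Then $\Ext^1(A,A')$ embeds in the space of maps of local systems $j^*A\to{}^pH^1(j^!A')$. Such a map is determined by its restriction to $\cN_\bR$. This proves the injectivity.

Finally, apply Theorem~\ref{t:main} and tensor with the invertible module $L(0,\chi)$, where $\chi=(n,\dots,n)$.
\end{proof}

\end{document}
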